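\documentclass[11pt]{amsart}

\usepackage{a4wide}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[T1]{fontenc}
\usepackage[colorlinks,citecolor=blue]{hyperref}

\newcommand\Def[1]{\textbf{#1}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\DD{\mathbb{D}}
\newcommand\EE{\mathbb{E}}
\newcommand\eps{\varepsilon}
\newcommand\inner[1]{\langle #1 \rangle}
\newcommand\defeq{\coloneqq}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\conv}{conv}
\DeclareMathOperator{\cone}{cone}
\DeclareMathOperator{\interior}{int}
\DeclareMathOperator{\artanh}{artanh}
\DeclareMathOperator{\flags}{flags}
\DeclareMathOperator{\MA}{MA}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}

\title{Anisotropic exterior angles, Funk balls, and Hanner polytopes}
\author{Claude}
\date{Autonomous unpublished manuscript}

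\begin{document}

\begin{abstract}
    The volume of a ball in the Funk geometry of a convex body is governed by
    the Mahler volume for small radii and, in the case of a polytope, by the
    number of flags for large radii. Faifman, Vernicos, and Walsh conjectured
    that, among centrally symmetric bodies, Hanner polytopes minimize this
    volume for every radius. We prove the conjecture in all dimensions and show
    that there are no other minimizers. We also obtain the corresponding sharp
    inequality for even convex functions.

    The proof uses the normal fans
    of a family of polytopes parametrized by the points of the body. The
    family comes from a skew deformation of the conformal lens used in the
    recent solution of the symmetric Mahler conjecture.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}

Let $K \subset \R^d$ be a \Def{symmetric body}, that is, a compact convex set
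with nonempty interior and $K=-K$. Its polar is
$K^\circ = \{ \xi : \inner{x,\xi} \le 1 \text{ for all } x \in K\}$.
Mahler~\cite{Mahler} conjectured that
\begin{equation}\label{eqn:mahler}
    \vol(K)\vol(K^\circ) \ \ge \ \frac{4^d}{d!} \, .
\end{equation}
Equality holds for \Def{Hanner polytopes}, by which we mean the linear images
of the polytopes obtained from $[-1,1]$ by repeatedly taking products and
polars. The same polytopes attain equality in a conjecture of
Kalai~\cite{Kalai} on the number of complete flags of faces of a symmetric
$d$-polytope $P$,
\begin{equation}\label{eqn:kalai}
    \flags(P) \ \ge \ 2^d \, d! \, .
\end{equation}
Both inequalities are now theorems. After the solution for $d=3$ by Iriyeh and
Shibata~\cite{IS}, inequality~\eqref{eqn:mahler} was established in all
dimensions in preprints of OpenAI~\cite{OAI-Mahler,OAI-balls}.
Winter~\cite{Winter} then showed that~\eqref{eqn:mahler}
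implies~\eqref{eqn:kalai}. In this paper we prove a one-parameter family of
sharp inequalities that has~\eqref{eqn:mahler} and~\eqref{eqn:kalai} as its two
limits.

The family comes from Funk geometry. For distinct $p,q \in \interior K$, let $b$
be the point where the ray from $p$ through $q$ leaves $K$. The \Def{Funk
distance} from $p$ to $q$ is $\log(|p-b|/|q-b|)$, and the \Def{Funk ball} of
radius $R$ about $p$ is
\[
    B_K(p,R) \ = \ p + (1-e^{-R})(K-p) \, .
\]
The \Def{Holmes--Thompson volume} of a Borel set $A \subseteq \interior K$ is
\[
    \vol_K(A) \ \defeq \ \frac{1}{\omega_d} \int_A \vol\bigl((K-x)^\circ\bigr)
    \, dx \, ,
\]
where $\omega_d$ is the volume of the Euclidean unit ball.
Faifman~\cite{Faifman} studied the volume of Funk balls as an extension of the
Mahler volume, and Faifman, Vernicos, and Walsh~\cite{FVW} determined its
growth for polytopes. The two limits are
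\[
    \lim_{R \to 0} \frac{\omega_d \vol_K(B_K(0,R))}{R^d} = \vol(K)\vol(K^\circ)
    \quad \text{ and } \quad
    \lim_{R \to \infty} \frac{\omega_d \vol_P(B_P(0,R))}{R^d} =
    \frac{\flags(P)}{(d!)^2} \, .
\]
It is conjectured in~\cite{FVW} that, for each fixed $R$, Hanner polytopes
minimize the volume among all symmetric bodies, and this is proved there for
unconditional bodies. The inequalities~\eqref{eqn:mahler}
and~\eqref{eqn:kalai} concern only the leading terms at $R=0$ and $R=\infty$.
Our main result settles the conjecture for every radius.

\begin{thm}\label{thm:main}
    Let $K \subset \R^d$ be a symmetric body, $p \in \interior K$, and $R>0$.
    Then
    \[
        \vol_K\bigl(B_K(p,R)\bigr) \ \ge \ \frac{2^d}{d!\,\omega_d}
        \bigl(\log(2e^R-1)\bigr)^d \, .
    \]
    Equality holds if and only if $p=0$ and $K$ is a Hanner polytope.
\end{thm}

The paper~\cite{FVW} also conjectures that simplices are the minimizers if
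symmetry is dropped. We do not address that question.

From now on we fix $R$ and set
\[
    r \ \defeq \ 1-e^{-R} \in (0,1) \qquad \text{ and } \qquad
    m_r \ \defeq \ \frac{2}{r} \log\frac{1+r}{1-r} \, .
\]
The inequality of Theorem~\ref{thm:main} extends from bodies to functions. We
write $\varphi^*(\xi) = \sup_x (\inner{x,\xi} - \varphi(x))$ for the Legendre
transform.

\begin{thm}\label{thm:functional}
    Let $\varphi : \R^d \to \R \cup \{\infty\}$ be even, convex, and lower
    semicontinuous with $0 < \int e^{-\varphi} < \infty$. Then
    \[
        \int_{\R^d}\int_{\R^d} e^{-\varphi(x) - \varphi^*(\xi) +
        r\inner{x,\xi}} \, d\xi \, dx \ \ge \ m_r^d \, ,
    \]
    and the constant is best possible.
\end{thm}

The normal cones at the vertices of a polytope tile $\R^d$, and we phrase this
fact as a relation among angles. A
\Def{cone angle} is a valuation $\alpha$ on polyhedral cones in $\R^d$ that
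vanishes on lower-dimensional cones and has $\alpha(\R^d)=1$. Backman, Manecke,
and Sanyal~\cite{BMS} derive the classical angle relations from identities
among indicator functions of cones. Hence these relations hold for all cone
angles, with no invariance assumed. In particular, if $\mathrm{N}_vL$ is the
normal cone of a $d$-polytope $L$ at a vertex $v$,
then~\cite[Theorem~1.1]{BMS}
\begin{equation}\label{eqn:ext}
    \sum_v \alpha(\mathrm{N}_vL) \ = \ 1 \, .
\end{equation}
The angle $\alpha$ and the polytope $L$ can be chosen independently, and we let
both vary with a point $x \in K$. For $\alpha$ we take the anisotropic angle,
in the sense of Gromov--Milman~\cite{GM}, of the body $(K-rx)^\circ$. This body
is not symmetric for $x \neq 0$, and its volume is the Holmes--Thompson density
that we wish to bound. For $L$ we take the polytopes provided by the following
result.

\begin{thm}\label{thm:fibers}
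    There is a continuous concave function $\mu : [-1,1] \to \R$, positive on
    $(-1,1)$ and depending only on $r$, with the following property. Let
    $P \subset \R^d$ be a symmetric $d$-polytope, let $V$ be the vertex set of
    $P^\circ$, and for $x \in \interior P$ define the \Def{fiber polytope}
    \[
        L_x \ \defeq \ \{ y \in \R^d : \inner{b,y} \le \mu(\inner{b,x})
        \text{ for all } b \in V \} \, .
    \]
    Then for almost all $x$, the set $S_v \subset V$ of inequalities that are
    tight at a vertex $v$ of $L_x$ is a basis of $\R^d$, and
    \begin{equation}\label{eqn:fibers}
        \int_P \ \sum_{v} \frac{|\det S_v|}{\prod_{b \in S_v}(1-r\inner{b,x})}
        \, dx \ \ge \ m_r^d \, ,
    \end{equation}
    where the sum is over the vertices of $L_x$.
\end{thm}

Our proofs of Theorem~\ref{thm:fibers} and of the equality case follow the
method that~\cite{OAI-Mahler} developed for~\eqref{eqn:mahler}, that is, for
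$r=0$. The following ideas are due to that work: slicing a complex domain built
from a planar lens, estimating the vertices of the slices by the mass of high
powers of holomorphic functions, packing the resulting simplices into the
polar, and obtaining metric medians from the tips of the lens. The new
ingredient is a lens that matches the Funk geometry. For $r>0$ our cone angles
are not even, so the upper and the lower boundary of the lens must carry
different harmonic measures. We construct an explicit skew lens for which these
measures are exactly the one-dimensional Funk densities, and we show that it is
still convex. All arguments are given in full, and no result
of~\cite{OAI-Mahler,OAI-balls} is assumed.

In Section~\ref{sec:angles} we deduce the inequality in Theorem~\ref{thm:main}
from~\eqref{eqn:ext} and Theorem~\ref{thm:fibers}. The lens is constructed in
Section~\ref{sec:lens}, and Theorem~\ref{thm:fibers} is proved in
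Section~\ref{sec:mass}. In Section~\ref{sec:equality} we determine the equality
cases with the help of a theorem of Hansen and Lima~\cite{HL}.
Theorem~\ref{thm:functional} is proved in Section~\ref{sec:functions}.

\section{Cone angles and Funk volumes}\label{sec:angles}

In this section we normalize the problem and reduce it to
Theorem~\ref{thm:fibers}. For a symmetric body $K \subset \R^d$ and $x \in K$,
set
\[
    K_x \ \defeq \ (K-rx)^\circ \qquad \text{ and } \qquad
    M_r(K) \ \defeq \ d! \int_K \vol(K_x) \, dx \, .
\]
The projective transformation
\[
    \pi_x(\xi) \ \defeq \ \frac{\xi}{1-r\inner{x,\xi}}
\]
maps $K^\circ$ onto $K_x$. Its Jacobian is
$\kappa(x,\xi) \defeq (1-r\inner{x,\xi})^{-d-1}$. We write $h_K$ for the
support function of $K$.

\begin{prop}\label{prop:formulas}
    For every symmetric body $K \subset \R^d$,
    \begin{equation}\label{eqn:formulas}
        M_r(K) \ = \ d! \int_K \int_{K^\circ} \kappa(x,\xi) \, d\xi \, dx \ = \
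        \int_K \int_{\R^d} e^{-h_K(\xi) + r\inner{x,\xi}} \, d\xi \, dx \, .
    \end{equation}
    The functional $M_r$ is continuous in the Hausdorff metric, invariant under
    linear isomorphisms and polarity, and multiplicative on Cartesian products.
    If $K$ is a Hanner polytope, then $M_r(K) = m_r^d$.
\end{prop}
\begin{proof}
    The first equality is the change of variables by $\pi_x$. The second
    follows from $d!\vol(Q^\circ) = \int e^{-h_Q}$ for $Q = K-rx$. The first
    integral gives the two invariances. It also gives continuity, as
    $\kappa \le (1-r)^{-d-1}$ on $K \times K^\circ$. The second integral gives
    multiplicativity. Finally,
    \[
        M_r([-1,1]) \ = \ \int_{-1}^1 \Bigl( \frac{1}{1-rx} + \frac{1}{1+rx}
        \Bigr) dx \ = \ m_r \, . \qedhere
    \]
\end{proof}

\begin{prop}\label{prop:center}
    For $p \in \interior K$ we have
    $d!\,\omega_d \vol_K(B_K(p,R)) \ge r^d M_r(K)$, with equality if and only
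    if $p=0$.
\end{prop}
\begin{proof}
    Since $B_K(p,R) = (1-r)p + rK$, the left-hand side equals
    \[
        r^d \int_K \int_{\R^d} e^{-h_K(\xi) + r\inner{x,\xi}} \,
        e^{(1-r)\inner{p,\xi}} \, d\xi \, dx \, .
    \]
    By the symmetry $(x,\xi) \mapsto (-x,-\xi)$, we may replace the last factor
    by $\cosh((1-r)\inner{p,\xi})$. If $p \neq 0$, this is larger than $1$ for
    almost all $\xi$.
\end{proof}

As $r\,m_r = 2\log(2e^R-1)$, Theorem~\ref{thm:main} amounts to the statement
that $M_r(K) \ge m_r^d$, with equality only for Hanner polytopes.

Let $P$ be a symmetric $d$-polytope, and let $V$ and $L_x$ be as in
Theorem~\ref{thm:fibers}. Since $V=-V$ spans $\R^d$ and $\mu>0$ on $(-1,1)$,
each $L_x$ is a $d$-polytope with the origin in its interior. For a basis
$S \subset V$, let $y_S(x)$ be the solution of the equations
$\inner{b,y} = \mu(\inner{b,x})$ for $b \in S$. We define
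\[
    X_S \ \defeq \ \{ x \in \interior P : y_S(x) \in L_x \}
    \qquad \text{ and } \qquad
    E(P) \ \defeq \ \bigcup_S \, X_S \times \conv(S \cup \{0\}) \, .
\]
Thus $E(P) \subseteq P \times P^\circ$. The angle relation yields the desired
inequality with a remainder term.

\begin{prop}\label{prop:defect}
    For every symmetric $d$-polytope $P$,
    \[
        M_r(P) \ \ge \ m_r^d \ + \ \frac{d!}{(1+r)^{d+1}} \,
        \vol\bigl( (P \times P^\circ) \setminus E(P) \bigr) \, .
    \]
\end{prop}
\begin{proof}
    For $x \in \interior P$, consider the cone angle
    \[
        \alpha_x(C) \ \defeq \ \frac{\vol(C \cap P_x)}{\vol(P_x)} \ = \
        \frac{1}{\vol(P_x)} \int_{C \cap P^\circ} \kappa(x,\xi) \, d\xi \, .
    \]
    The second equality holds because $\pi_x$ preserves rays through the
    origin. By Theorem~\ref{thm:fibers}, for almost all $x$ the normal cones at
    the vertices of $L_x$ are precisely the cones $\cone(S)$ with $x \in X_S$.
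    Relation~\eqref{eqn:ext} for $\alpha_x$ and $L_x$ therefore reads
    \[
        \vol(P_x) \ = \ \sum_{S \,:\, x \in X_S} \int_{\cone(S) \cap P^\circ}
        \kappa(x,\xi) \, d\xi \, .
    \]
    We split $\cone(S) \cap P^\circ$ into the simplex $\conv(S \cup \{0\})$ and
    the rest. The simplex contributes
    \[
        \vol\bigl(\conv(\pi_x(S) \cup \{0\})\bigr) \ = \
        \frac{|\det S|}{d! \prod_{b \in S}(1-r\inner{b,x})} \, .
    \]
    The remaining parts cover $\{ \xi \in P^\circ : (x,\xi) \notin E(P)\}$, and
    on them $\kappa \ge (1+r)^{-d-1}$. Now integrate over $x$ and
    use~\eqref{eqn:fibers}.
\end{proof}

Every symmetric body is a limit of symmetric polytopes. By continuity of $M_r$
we obtain the inequality in Theorem~\ref{thm:main}.

\begin{cor}\label{cor:ineq}
    Every symmetric body $K \subset \R^d$ satisfies $M_r(K) \ge m_r^d$.
\end{cor}

\section{Skew lenses and fiber polytopes}\label{sec:lens}

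We now construct the function $\mu$. Its graph will be, up to a shear, the
upper boundary of a planar domain whose harmonic measure has a prescribed
projection to the real axis. Such domains appear in the conformal Skorokhod
embedding of Gross~\cite{Gross}, where they are symmetric about the real axis.
Ours is symmetric about the origin only.

Let $\DD \subset \C$ be the open unit disc. We set
\[
    \gamma \ \defeq \ \frac1\pi \log\frac{1+r}{1-r} \qquad \text{ and } \qquad
    F(\zeta) \ \defeq \ \frac{4\gamma}{\pi r} \sum_{k \ge 1 \text{ odd}}
    \frac{\zeta^k}{k(k+i\gamma)} \, .
\]
Note that $m_r = 2\pi\gamma/r$. The function $F$ is odd, holomorphic on $\DD$,
and continuous on $\overline{\DD}$. For $r \to 0$ it tends to
$\frac{8}{\pi^2}\sum_{k \text{ odd}} \zeta^k/k^2$, the map used
in~\cite{OAI-Mahler}. We write
\[
    F(e^{i\theta}) \ = \ u(\theta) + i\,v(\theta) \quad \text{ for }
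    0 \le \theta \le \pi \, , \qquad \text{ and } \qquad v_0 \ \defeq \ v(0)
    \, .
\]

\begin{lem}\label{lem:ode}
    The functions $u$ and $v$ are real-analytic on $(0,\pi)$ and satisfy
    \begin{equation}\label{eqn:ode}
        1 - r\,u(\theta) \ = \ (1-r)e^{\gamma\theta} \qquad \text{ and } \qquad
        v'(\theta) \ = \ \gamma\, v(\theta) + \frac{2\gamma}{\pi r}
        \log\cot\frac\theta2 \, .
    \end{equation}
    In particular, $u$ decreases from $1$ to $-1$, and it maps the measure
    $\frac{d\theta}{2\pi}$ on $(0,\pi)$ to the measure
    \begin{equation}\label{eqn:harmonic}
        \frac{dq}{m_r(1-rq)} \qquad \text{ on } (-1,1) \, .
    \end{equation}
\end{lem}
\begin{proof}
    Comparing coefficients shows that
    \[
        \zeta F'(\zeta) + i\gamma F(\zeta) \ = \ \frac{4\gamma}{\pi r}
        \artanh \zeta \, .
    \]
    As a solution of this linear differential equation, $F$ extends
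    holomorphically across the open upper half of the unit circle. There we
    have $\artanh e^{i\theta} = \frac12\log\cot\frac\theta2 + \frac{i\pi}{4}$,
    and hence
    \[
        u' + iv' \ = \ \gamma(u+iv) - \frac{\gamma}{r} + i\,\frac{2\gamma}{\pi
        r}\log\cot\frac\theta2 \, .
    \]
    The imaginary part is the second equation in~\eqref{eqn:ode}. The real part
    gives $1-ru(\theta) = (1-ru(0))e^{\gamma\theta}$. Since $F$ is odd,
    $u(\pi)=-u(0)$, and together with $e^{\gamma\pi} = \frac{1+r}{1-r}$ this
    forces $u(0)=1$. The last claim follows from $2\pi|u'| = m_r(1-ru)$.
\end{proof}

We can thus define a continuous function $\mu : [-1,1] \to \R$ by
\[
    \mu(u(\theta)) \ \defeq \ v(\theta) - v_0\,u(\theta) \, .
\]

\begin{prop}\label{prop:mu}
    The function $\mu$ vanishes at $\pm1$. On $(-1,1)$ it is real-analytic
    with $\mu''<0$ and $\mu>0$. With $c_\pm \defeq \frac{2}{\pi(1 \mp r)}$, we
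    have
    \begin{equation}\label{eqn:tips}
        \lim_{\eps \to 0^+} \frac{\mu(\pm(1-\eps s))}{\eps\log(1/\eps)} \ = \
        c_\pm \, s \qquad \text{ uniformly for } s \in [0,2] \, .
    \end{equation}
\end{prop}
\begin{proof}
    We have $\mu(1)=0$ by definition, and $\mu(-1) = v(\pi)+v(0) = 0$ because
    $F$ is odd. Analyticity follows from $u' \neq 0$. Differentiating
    \eqref{eqn:ode} gives $u'' = \gamma u'$ and
    $v'' - \gamma v' = -\frac{2\gamma}{\pi r \sin\theta}$. Therefore
    \[
        \mu''(u) \ = \ \frac{v''u' - v'u''}{(u')^3} \ = \
        -\frac{2\gamma}{\pi r\,(u')^2\sin\theta} \ < \ 0 \, ,
    \]
    which also shows that $\mu$ is positive on $(-1,1)$.

    Let $\theta \to 0^+$. By~\eqref{eqn:ode}, both $v(\theta)-v(0)$ and
    $v(\pi-\theta)-v(\pi)$ are asymptotic to
    $\frac{2\gamma}{\pi r}\theta\log(1/\theta)$, whereas
    \[
        1-u(\theta) \ \sim \ \frac{\gamma(1-r)}{r}\,\theta \qquad \text{ and }
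        \qquad 1+u(\pi-\theta) \ \sim \ \frac{\gamma(1+r)}{r}\,\theta \, .
    \]
    Hence $\mu(\pm(1-t)) = (c_\pm + o(1))\, t\log(1/t)$ for $t \to 0^+$. Put
    $t = \eps s$. Since $s\log(1/s)$ is bounded on $(0,2]$, we
    obtain~\eqref{eqn:tips}.
\end{proof}

The \Def{skew lens} is the bounded convex domain
\[
    D \ \defeq \ \{ q + i(t + v_0 q) \ : \ -1<q<1, \ -\mu(-q) < t < \mu(q) \}
    \, .
\]

\begin{cor}\label{cor:conformal}
    The function $F$ maps $\DD$ biholomorphically onto $D$, and $F(0)=0$.
\end{cor}
\begin{proof}
    By construction, $F$ maps the upper half of the unit circle bijectively
    onto the upper boundary of $D$, from right to left. As $F$ is odd, it maps
    the lower half onto the lower boundary. So $F(e^{i\theta})$ traverses the
    Jordan curve $\partial D$ once in the positive direction. By the argument
    principle, $F$ takes every value in $D$ exactly once on $\DD$ and takes no
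    value outside $\overline D$. Since $F(\DD)$ is open, it equals $D$.
\end{proof}

The next proposition is the first half of Theorem~\ref{thm:fibers}.

\begin{prop}\label{prop:simple}
    For almost all $x \in \interior P$, exactly $d$ inequalities are tight at
    each vertex of $L_x$.
\end{prop}
\begin{proof}
    Every vertex is of the form $y_S(x)$ for a basis $S \subset V$. Let
    $b_0 \in V \setminus S$ and write $b_0 = \sum_{b \in S} \lambda_b b$. In
    the coordinates $q_b = \inner{b,x}$, the slack of the inequality of $b_0$
    at $y_S(x)$ is
    \[
        g(x) \ = \ \mu\Bigl( \sum_{b \in S} \lambda_b q_b \Bigr) -
        \sum_{b \in S} \lambda_b \, \mu(q_b) \, .
    \]
    This function is real-analytic on the connected set $\interior P$, so it
    suffices to show that it is not identically zero. If
    $\lambda_b,\lambda_{b'} \neq 0$ for some $b \neq b'$, then the mixed
    derivative with respect to $q_b$ and $q_{b'}$ is
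    $\lambda_b\lambda_{b'}\mu''(\inner{b_0,x}) \neq 0$. Otherwise $b_0$ is a
    multiple of some $b \in S$. Both are vertices of $P^\circ$, so $b_0=-b$ and
    $g = \mu(-q_b)+\mu(q_b) > 0$.
\end{proof}

\section{Counting vertices with holomorphic maps}\label{sec:mass}

In this section we prove~\eqref{eqn:fibers}. We first express its left-hand
side through Haar measures of subsets of tori, and then bound these measures by
a Monge--Amp\`ere mass.

Write $V = \{\pm b_1,\dots,\pm b_n\}$ with $|V|=2n$, and extend
$\inner{\cdot,\cdot}$ bilinearly to $\C^d$. Let $\mathcal{B}$ be the collection
of sets $I \subseteq \{1,\dots,n\}$ for which $(b_j)_{j \in I}$ is a basis. For
$I \in \mathcal{B}$ and $\zeta \in \overline{\DD}{}^I$, let
$z_I(\zeta) \in \C^d$ be the solution of the equations
$\inner{b_j,z} = F(\zeta_j)$ for $j \in I$. The set
\[
    A_I \ \defeq \ \{ \zeta \in \overline{\DD}{}^I \ : \
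    \inner{b_j,z_I(\zeta)} \in \overline D \text{ for all } j = 1,\dots,n \}
\]
is closed. Let $\sigma$ be the Haar probability measure on the torus
$(\partial\DD)^I$, viewed as a measure on $\overline{\DD}{}^I$.

\begin{prop}\label{prop:torus}
    The left-hand side of~\eqref{eqn:fibers} equals
    $m_r^d \sum_{I \in \mathcal{B}} \sigma(A_I)$.
\end{prop}
\begin{proof}
    Write $z \in \C^d$ as $z = x + i(y + v_0x)$ with $x,y \in \R^d$. By the
    definition of $D$, we have $\inner{b_j,z} \in \overline D$ for all $j$ if
    and only if $x \in P$ and $\inner{b,y} \le \mu(\inner{b,x})$ for all
    $b \in V$.

    Fix $I \in \mathcal{B}$ and signs $\delta \in \{\pm1\}^I$, and let
    $S = \{\delta_jb_j : j \in I\}$. Let $T_\delta$ be the part of the torus on
    which $\zeta_j = \delta_je^{i\theta_j}$ with $0<\theta_j<\pi$. Since $F$ is
    odd, for $\zeta \in T_\delta$ the point $z = z_I(\zeta)$ is given by
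    \[
        \inner{\delta_jb_j,x} \ = \ u(\theta_j) \qquad \text{ and } \qquad
        \inner{\delta_jb_j,y} \ = \ \mu(u(\theta_j)) \qquad \text{ for }
        j \in I \, .
    \]
    Unless $x$ lies in the null set $\partial P$, it follows that
    $\zeta \in A_I$ if and only if $x \in X_S$. Using~\eqref{eqn:harmonic} and
    the substitution $q_b = \inner{b,x}$ for $b \in S$, we get
    \[
        \sigma(A_I \cap T_\delta) \ = \ \frac{1}{m_r^d} \int_{X_S}
        \frac{|\det S|}{\prod_{b \in S}(1-r\inner{b,x})} \, dx \, .
    \]
    The sets $T_\delta$ partition the torus up to a null set, and every basis
    $S \subset V$ arises from exactly one pair $(I,\delta)$. Summing over all
    pairs and using Proposition~\ref{prop:simple} proves the claim.
\end{proof}

For a smooth real function $\phi$ on an open subset of $\C^d$, set
\[
    \MA(\phi) \ \defeq \ \frac{d!}{\pi^d} \det\Bigl( \frac{\partial^2\phi}
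    {\partial z_k\,\partial\bar z_l} \Bigr)_{k,l} \, .
\]
This is the Lebesgue density of the form
$(\frac{i}{2\pi}\partial\bar\partial\phi)^d$. It is nonnegative if $\phi$ is
plurisubharmonic. By Stokes' theorem, its integral does not change if $\phi$ is
smoothly modified on a compact subset of the domain. The following lemma is a
special case of Demailly's comparison theorem for Lelong
numbers~\cite[Ch.~III]{Demailly}. We include a direct proof.

\begin{lem}\label{lem:mass}
    Let $\Omega \subseteq \C^d$ be an open set containing $0$, and let
    $\tau = \sum_j |h_j|^2$ for finitely many holomorphic functions $h_j$ on
    $\Omega$. Suppose that $\tau$ vanishes only at $0$, that
    $\tau(z) = O(|z|^{2N})$ near $0$ for some $N \ge 1$, and that
    $\{\tau \le s\}$ is compact for all $s<1$. Then
    \[
        \int_{\{\tau<1\}} \MA(\tau) \ \ge \ N^d \, .
    \]
\end{lem}
\begin{proof}
    Fix $0<a<a'<s<1$. Choose a smooth convex function $\chi : \R \to \R$ with
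    $\chi(t)=e^t$ for $t \ge \log s$ and $\chi'(t)=a'$ for all sufficiently
    negative $t$. Then $\phi \defeq \chi(\log\tau)$ is smooth and
    plurisubharmonic on $\Omega\setminus\{0\}$. It equals $\tau$ where
    $\tau \ge s$, and $\phi \le a'N\log|z|^2 + O(1)$ near $0$.

    Let $U \subset \{\tau<1\}$ be a closed ball about $0$. For $0<\eps\le1$ set
    \[
        \psi_\eps(z) \ \defeq \ aN\log(|z|^2+\eps) - c \, ,
    \]
    where $c$ is so large that $\psi_1 < \phi-1$ on $\partial U$. Since $a<a'$,
    there is a smaller ball $U'$ about $0$, independent of $\eps$, on which
    $\psi_\eps > \phi+1$.

    Let $\max_*$ be a regularized maximum: a smooth convex function of two
    variables, nondecreasing in each, that equals the maximum whenever the
    arguments differ by at least $1$. Define
    $\Phi_\eps \defeq \max_*(\phi,\psi_\eps)$ on $U$ and $\Phi_\eps \defeq \phi$
    outside $U$. This function equals $\psi_\eps$ on $U'$, and it is smooth and
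    plurisubharmonic on $\{\tau<1\}$. It agrees with $\tau$ outside the compact
    set $U \cup \{\tau \le s\}$. Consequently
    \[
        \int_{\{\tau<1\}} \MA(\tau) \ = \ \int_{\{\tau<1\}} \MA(\Phi_\eps)
        \ \ge \ \int_{U'} \MA(\psi_\eps) \ = \ (aN)^d \, \frac{d!}{\pi^d}
        \int_{U'} \frac{\eps}{(|z|^2+\eps)^{d+1}} \, .
    \]
    The right-hand side tends to $(aN)^d$ for $\eps \to 0$. Now let $a \to 1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fibers}]
    By Propositions~\ref{prop:mu}, \ref{prop:simple}, and~\ref{prop:torus}, it
    remains to show that $\sum_I \sigma(A_I) \ge 1$. By
    Corollary~\ref{cor:conformal}, the functions
    $f_j(z) \defeq F^{-1}(\inner{b_j,z})$ are holomorphic on the bounded open
    set
    \[
        \Omega \ \defeq \ \{ z \in \C^d : \inner{b_j,z} \in D \text{ for all }
        j = 1,\dots,n \} \, .
    \]
    For an integer $N \ge 1$, let $\tau \defeq \sum_j |f_j^N|^2$. Then
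    $\tau = O(|z|^{2N})$, and $\tau$ vanishes only at $0$ because the $b_j$
    span $\R^d$. If $\tau(z) \le s<1$, then every $\inner{b_j,z}$ lies in the
    compact subset $F(\{|\zeta|^{2N} \le s\})$ of $D$. Hence $\{\tau \le s\}$
    is compact. Lemma~\ref{lem:mass} and the Cauchy--Binet formula give
    \[
        1 \ \le \ \sum_{I \in \mathcal{B}} \frac{d!}{\pi^dN^d}
        \int_{\{\tau<1\}} \Bigl| \det\Bigl( \frac{\partial f_j^N}{\partial z_k}
        \Bigr)_{j \in I,\,k} \Bigr|^2 \, .
    \]
    Sets $I \notin \mathcal{B}$ do not contribute, since the gradient of $f_j$
    is a multiple of $b_j$.

    In the term of $I$ we substitute $\zeta = (f_j(z))_{j \in I}$. This map is
    injective with inverse $z_I$, and it sends $\{\tau<1\}$ into
    $A_I \cap \{ \sum_j |\zeta_j|^{2N} < 1\}$. So the term is at most
    $\sigma_N(A_I)$, where $\sigma_N$ is the measure with density
    \[
        \frac{d!}{\pi^d} \prod_{j \in I} N|\zeta_j|^{2N-2} \qquad \text{ on }
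        \quad \Bigl\{ \zeta : \sum_{j \in I} |\zeta_j|^{2N} < 1 \Bigr\} \, .
    \]
    In the coordinates $\zeta_j = t_j^{1/(2N)}e^{i\theta_j}$, this measure is
    $d! \prod_j dt_j \frac{d\theta_j}{2\pi}$, where $t$ ranges over the simplex
    $\{t_j>0, \sum_j t_j<1\}$. Thus $\sigma_N$ is a probability measure, and
    $\sigma_N \to \sigma$ weakly for $N \to \infty$. As the sets $A_I$ are
    closed, we conclude that
    \[
        1 \ \le \ \limsup_{N \to \infty} \sum_{I \in \mathcal{B}} \sigma_N(A_I)
        \ \le \ \sum_{I \in \mathcal{B}} \sigma(A_I) \, . \qedhere
    \]
\end{proof}

\section{Equality and metric medians}\label{sec:equality}

We call a symmetric body $K \subset \R^d$ \Def{extremal} if $M_r(K)=m_r^d$. To
finish the proof of Theorem~\ref{thm:main}, we show that extremal bodies are
Hanner polytopes. The first step exploits the remainder term in
Proposition~\ref{prop:defect}.

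\begin{lem}\label{lem:contact}
    Let $K \subset \R^d$ be extremal, $x \in K$, and $\eta \in K^\circ$. Then
    there are $y \in \R^d$ and $b_1,\dots,b_d \in K^\circ$ such that
    $\eta \in \conv(0,b_1,\dots,b_d)$ and
    \begin{equation}\label{eqn:contact}
        \inner{b,y} \ \le \ \mu(\inner{b,x}) \qquad \text{ for all }
        b \in K^\circ \, ,
    \end{equation}
    with equality for $b = b_1,\dots,b_d$.
\end{lem}
\begin{proof}
    Choose symmetric polytopes $P_k \to K$. Then $M_r(P_k) \to m_r^d$, and by
    Proposition~\ref{prop:defect} the volume of
    $(P_k \times P_k^\circ) \setminus E(P_k)$ tends to $0$. Every neighborhood
    of $(x,\eta)$ meets $K \times K^\circ$ in a set of positive volume, and
    therefore it meets $E(P_k)$ for all large $k$. So there are points
    $(x_k,\eta_k) \in E(P_k)$ converging to $(x,\eta)$.

    By definition, $x_k \in X_{S_k}$ and $\eta_k \in \conv(S_k \cup \{0\})$ for
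    a basis $S_k$ of vertices of $P_k^\circ$. Let $y_k \defeq y_{S_k}(x_k)$.
    The function $b \mapsto \mu(\inner{b,x_k}) - \inner{b,y_k}$ vanishes on
    $S_k$ and is nonnegative at the vertices of $P_k^\circ$. Being concave, it
    is nonnegative on all of $P_k^\circ$. In particular
    $y_k \in (\max\mu)\,P_k$. We pass to a subsequence along which $y_k$ and
    the $d$ elements of $S_k$ converge. The limits have the required
    properties.
\end{proof}

Let $\|\cdot\|$ be the norm with unit ball $K$. The \Def{metric interval}
between $p,q \in \R^d$ is the compact convex set
\[
    J(p,q) \ \defeq \ \{ w \in \R^d : \|w-p\| + \|w-q\| = \|p-q\| \} \, .
\]
A \Def{median} of three points is a point that lies in the metric interval
between any two of them.

\begin{prop}\label{prop:median}
    If $K$ is extremal, then any three points of $\R^d$ have a median.
\end{prop}
\begin{proof}
    Call the points $p,q,z$. We may assume that $p \neq q$ and that
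    $z \notin J \defeq J(p,q)$. After a translation and a dilation, $p = -c_+a$
    and $q = c_-a$ with $\|a\|=1$, where $c_\pm$ are the constants of
    Proposition~\ref{prop:mu}. Let $m \in J$ be a point nearest to $z$ in the
    norm $\|\cdot\|$. Separating $J$ from the open ball of radius $\|z-m\|$
    about $z$, we find $\eta \in \partial K^\circ$ with
    \begin{equation}\label{eqn:separate}
        \inner{\eta,z-w} \ \ge \ \|z-m\| \qquad \text{ for all } w \in J \, .
    \end{equation}

    By Proposition~\ref{prop:formulas}, the body
    \[
        K' \ \defeq \ (K^\circ \times [-1,1])^\circ \ = \ \{ (x,s) \in \R^{d+1}
        : \|x\|+|s| \le 1 \}
    \]
    is extremal as well. For $0<\eps<1$ we apply Lemma~\ref{lem:contact} to
    $K'$ and the points $(\eps a,1-\eps) \in K'$ and
    $(\eta,0) \in (K')^\circ$. We obtain a vector
    $(y,y_0) \in \R^d \times \R$ such that, for all $\beta \in K^\circ$,
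    \begin{equation}\label{eqn:two-sides}
    \begin{aligned}
        \inner{\beta,y} + y_0 \ &\le \
            \mu\bigl(1-\eps(1-\inner{\beta,a})\bigr) \, , \\
        \inner{\beta,y} - y_0 \ &\le \
            \mu\bigl(-1+\eps(1+\inner{\beta,a})\bigr) \, .
    \end{aligned}
    \end{equation}
    These are the inequalities~\eqref{eqn:contact} for $b=(\beta,1)$ and
    $b=(\beta,-1)$.

    The slack in~\eqref{eqn:contact} is a nonnegative concave function of $b$.
    If it vanishes at $(\beta,s)$ with $|s|<1$, then it vanishes at both points
    $(\beta,\pm1)$. We can therefore write $(\eta,0) = \sum_l t_l(\beta_l,s_l)$
    with at most $2d+2$ terms, where $t_l \ge 0$, $\sum_l t_l \le 1$,
    $s_l=\pm1$, and each $(\beta_l,s_l)$ gives equality
    in~\eqref{eqn:two-sides}. Since $\eta \in \partial K^\circ$, we have
    $\sum_l t_l = 1$. Hence the weights with $s_l=1$ sum to $\frac12$, as do
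    those with $s_l=-1$.

    Divide~\eqref{eqn:two-sides} by $\eps\log(1/\eps)$. By~\eqref{eqn:tips},
    the right-hand sides converge uniformly in $\beta$ for $\eps \to 0$. In
    particular, the vectors $(y,y_0)/(\eps\log(1/\eps))$ stay bounded. Along a
    sequence $\eps \to 0$ they converge to some $(w,w_0)$, and all $t_l$,
    $\beta_l$, $s_l$ converge too. In the limit,
    \eqref{eqn:two-sides} becomes
    \[
        \inner{\beta,w-p} \ \le \ c_+ - w_0 \qquad \text{ and } \qquad
        \inner{\beta,w-q} \ \le \ c_- + w_0 \qquad \text{ for all }
        \beta \in K^\circ \, .
    \]
    Thus $\|w-p\|+\|w-q\| \le c_+ + c_- = \|p-q\|$, which means that $w \in J$.
    Let $\beta_+,\beta_- \in K^\circ$ be the weighted averages of the limits
    $\beta_l$ with $s_l=1$ and $s_l=-1$, respectively. Then
    \[
        \beta_+ + \beta_- \ = \ 2\eta \, , \qquad
        \inner{\beta_+,w-p} \ = \ c_+ - w_0 \, , \qquad
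        \inner{\beta_-,w-q} \ = \ c_- + w_0 \, .
    \]
    Together with~\eqref{eqn:separate} and $m \in J$, this yields
    \begin{align*}
        \|z-p\|+\|z-q\| \ &\ge \ \inner{\beta_+,z-p} + \inner{\beta_-,z-q}
        \ = \ 2\inner{\eta,z-w} + \|p-q\| \\
        &\ge \ \bigl(\|z-m\|+\|m-p\|\bigr) + \bigl(\|z-m\|+\|m-q\|\bigr) \, .
    \end{align*}
    By the triangle inequality, $m$ lies in $J(z,p)$ and in $J(z,q)$.
\end{proof}

A normed space has the \Def{$3.2$ intersection property} if any three closed
balls that meet pairwise have a common point. This property goes back to
Hanner~\cite{Hanner}, and the spaces that have it are classified.

\begin{thm}[Hansen--Lima~\cite{HL}]\label{thm:HL}
    A nonzero finite-dimensional real normed space with the $3.2$ intersection
    property is isometric to a space obtained from copies of $\R$ by repeated
    $\ell_1$-sums and $\ell_\infty$-sums. Equivalently, its unit ball is a
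    Hanner polytope.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
    The inequality follows from Proposition~\ref{prop:center} and
    Corollary~\ref{cor:ineq}. Equality holds if and only if $p=0$ and $K$ is
    extremal. Hanner polytopes are extremal by Proposition~\ref{prop:formulas}.

    Conversely, let $K$ be extremal and consider three balls $p_j+\varrho_jK$
    that meet pairwise. Let $m$ be a median of their centers and put
    $\delta_j \defeq \|p_j-m\|$. Then
    $\varrho_j+\varrho_k \ge \|p_j-p_k\| = \delta_j+\delta_k$ for $j \neq k$.
    If $\delta_j \le \varrho_j$ for all $j$, then $m$ is a common point.
    Otherwise, say $\delta_1>\varrho_1$, and move $m$ towards $p_1$ by the
    distance $\delta_1-\varrho_1$. The new point lies in the first ball. It
    lies in the other two because $\delta_1-\varrho_1 \le \varrho_j-\delta_j$
    for $j=2,3$. By Theorem~\ref{thm:HL}, $K$ is a Hanner polytope.
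\end{proof}

\section{Even convex functions}\label{sec:functions}

Write $M_r(\varphi)$ for the integral in Theorem~\ref{thm:functional}. If
$\varphi$ is $0$ on a symmetric body $K$ and $\infty$ elsewhere, then
$M_r(\varphi) = M_r(K)$ by~\eqref{eqn:formulas}. So the constant $m_r^d$ cannot
be improved. To prove the inequality, we encode $\varphi$ by bodies of
increasing dimension. For the volume product this device is due to
Artstein-Avidan, Klartag, and Milman~\cite{AKM}; see also Fradelizi and
Meyer~\cite{FM}.

\begin{proof}[Proof of Theorem~\ref{thm:functional}]
    Adding a constant to $\varphi$ does not change $M_r(\varphi)$, so let
    $\varphi \ge \varphi(0)=0$. Assume first that $\varphi \le A$ on a
    symmetric body $Q$ and that $\varphi=\infty$ outside $Q$.

    Let $(s_1,\eta_1),(s_2,\eta_2),\dots$ be independent random points of
    $[-1,1]\times\R$ with density $e^{-|\eta|+rs\eta}/m_r$. Given $s_1$ and the
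    sign of $\eta_1$, the variable $|\eta_1|-rs_1\eta_1$ is exponential with
    mean $1$. Hence $t \defeq \EE|\eta_1|$ satisfies
    \begin{equation}\label{eqn:mean}
        t \ = \ 1 + r\,\EE[s_1\eta_1] \, .
    \end{equation}
    For $n>A/t$, put $a_n(x) \defeq 1-\frac{\varphi(x)}{tn}$ and consider the
    symmetric body
    \[
        K_n \ \defeq \ \{ (x,a_n(x)s) : x \in Q, \ s \in [-1,1]^n \} \ \subset
        \ \R^{d+n} \, .
    \]
    With $g(T,\xi) \defeq \max_{x \in Q}(\inner{x,\xi}-T\varphi(x))$, its
    support function is
    $h_{K_n}(\xi,\eta) = \|\eta\|_1 + g(\frac{\|\eta\|_1}{tn},\xi)$. Set
    \[
        T_n \ \defeq \ \frac{1}{tn}\sum_{j=1}^n|\eta_j| \qquad \text{ and }
        \qquad T_n' \ \defeq \ \frac{1}{tn}\sum_{j=1}^n s_j\eta_j \, .
    \]
    Corollary~\ref{cor:ineq} and~\eqref{eqn:formulas} give
    \[
        m_r^d \ \le \ \frac{M_r(K_n)}{m_r^n} \ = \ \int_Q\int_{\R^d}
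        \EE\Bigl[ a_n(x)^n \, e^{-r\varphi(x)T_n' - g(T_n,\xi) +
        r\inner{x,\xi}} \Bigr] \, d\xi \, dx \, .
    \]
    By the law of large numbers and~\eqref{eqn:mean}, we have $T_n \to 1$ and
    $rT_n' \to 1-\frac1t$ almost surely. Moreover
    $a_n(x)^n \to e^{-\varphi(x)/t}$. So the expression in brackets converges
    almost surely to $e^{-\varphi(x)-\varphi^*(\xi)+r\inner{x,\xi}}$. Since
    $|T_n'| \le T_n$ and $g(T_n,\xi) \ge h_Q(\xi)-AT_n$, it is at most
    $e^{2AT_n}e^{-(1-r)h_Q(\xi)}$. As $|\eta_1|$ has a finite exponential
    moment, $\EE[e^{4AT_n}]$ is bounded for large $n$. We may therefore pass to
    the limit in the expectation by uniform integrability, and in the integral
    by dominated convergence. This proves $M_r(\varphi) \ge m_r^d$.

    For general $\varphi$ and $A \ge 1$, the set $\{\varphi \le A\}$ is a
    symmetric body. Let $\varphi_A$ be equal to $\varphi$ on this set and to
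    $\infty$ elsewhere. Then $\varphi_A$ decreases to $\varphi$ and
    $\varphi_A^*$ increases to $\varphi^*$ for $A \to \infty$. From
    $\inner{x,\xi} \le \varphi_A(x)+\varphi_A^*(\xi)$ we see that the integrand
    of $M_r(\varphi_A)$ is at most $e^{-(1-r)(\varphi(x)+\varphi_1^*(\xi))}$.
    This bound is integrable, because $\varphi$ and $\varphi_1^*$ grow at least
    linearly. Hence $M_r(\varphi) = \lim_{A \to \infty} M_r(\varphi_A) \ge
    m_r^d$.
\end{proof}

\end{document}
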